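\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\mL{\mathbb L}\def\tL{\widetilde{\mathbb L}}\def\mW{\mathbb W}
\def\E{\mathbf E}\def\bP{\mathbf P}\def\1{\mathbf 1}
\def\sF{\mathscr F}\def\sI{\mathscr I}\def\cA{\mathcal A}\def\cB{\mathcal B}
\def\dif{\mathrm d}\def\p{\partial}\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\uni{\tL^{d;{\rm uni}}_\infty}

\begin{document}

\title{The exact range of the $L^q(L^p)$-theory of stochastic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all exponents for which the conditions $\nabla\sigma\in\tL^{p_1}_{q_1}$ and
$b\in\tL^{p_2}_{q_2}$ imply pathwise uniqueness for the uniformly nondegenerate equation
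$$\dif X_t=b(t,X_t)\dif t+\sigma(t,X_t)\dif W_t$$
in $\R^d$, $d\ge2$. They are given by $p_i>d$ and $\frac d{p_i}+\frac2{q_i}\le1$, $i=1,2$.
In this range no a priori estimate is imposed on the solutions, and the Bismut--Elworthy--Li
formula holds. At the excluded endpoint, we construct arbitrarily small divergence-free drifts
in $C([0,1];L^d)$ with infinitely many strong solutions from every point. We also give an
explicit time-independent drift in $L^2(\R^2)$ with no strong solution from any point.

\medskip\noindent
\textbf{Keywords}: pathwise uniqueness, critical drift, Krylov's estimate, convex integration.

\noindent
\textbf{AMS 2020 Mathematics Subject Classification}: 60H10, 60J60.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\ge2$ and $T>0$. We study the stochastic differential equation (SDE)
\begin{equation}\label{SDE}
\dif X_t=b(t,X_t)\dif t+\sigma(t,X_t)\dif W_t,\qquad X_0=x\in\R^d,\quad t\in[0,T],
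\end{equation}
where $W$ is a $d$-dimensional Brownian motion and $b,\sigma$ are Borel. A \emph{solution} is
a continuous adapted process, on some filtered space carrying $W$, that satisfies
$\int_0^T|b(t,X_t)|\dif t<\infty$ a.s.\ and \eqref{SDE}. It is \emph{strong} if it is adapted
to the completed filtration of $W$. For $p,q\in[1,\infty]$ let
$\mL^p_q:=L^q([0,T];L^p(\R^d))$, and let $\tL^p_q$ be the localized space with norm
$\sup_z\|f\1_{B_1(z)}\|_{\mL^p_q}$. As in \cite{XXZZ}, $\uni$ consists of those $f\in\tL^d_\infty$
whose spatial mollifications converge to $f$ in $\tL^d_\infty$. It contains $C([0,T];L^d)$.

For $\sigma=I$, strong well-posedness was proved by Veretennikov \cite{Ve} for bounded $b$,
and by Krylov and R\"ockner \cite{KR} for $b\in\mL^p_q$ with $\frac dp+\frac2q<1$. Xia, Xie,
Zhang and Zhao \cite[Theorem 1.1]{XXZZ} treated uniformly continuous $\sigma$ with
$\nabla\sigma\in\tL^{p_1}_{q_1}$, $b\in\tL^{p_2}_{q_2}$ and $\frac d{p_i}+\frac2{q_i}<1$. They also
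obtained weak differentiability and a derivative formula. For $b\in\uni$ they proved weak
existence, and uniqueness in law among solutions that satisfy Krylov's estimate
\cite[Theorem 1.4]{XXZZ}.

The critical line $\frac dp+\frac2q=1$ has been studied intensively. Beck, Flandoli, Gubinelli
and Maurelli \cite{BFGM} treated almost all starting points. For $d\ge3$ and every starting
point, strong solutions were constructed by Krylov \cite{Kr21} for time-independent
$\nabla\sigma,b\in L^d$, and by R\"ockner and Zhao \cite{RZ} for $\sigma=I$ and $b$ critical or in
$C([0,T];L^d)$. Morrey and form-bounded coefficients were treated in \cite{Kr22,Kr26,KM,BK}, and
most recently by Luo and Zhao \cite{LZ}. Two questions were left open.
First, in these time-dependent results uniqueness is in general \emph{conditional}: the
solutions are required to satisfy a Krylov estimate. R\"ockner and Zhao ask whether this
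restriction can be removed \cite[Remark 1.2(iii)]{RZ}, and Krylov \cite{Kr22} removed it for
$p\ge d+1$. Second, functions in $L^2(\R^2)$ need not be form-bounded, so none of these works
covers the planar case of \cite{Kr21}.

In the negative direction, uniqueness in law can fail if $p>d$ and $\frac dp+\frac2q>1$
\cite[Remark 1.11]{GG}, and for divergence-free $b\in C([0,T];L^p)$ with $p<d$ \cite{LR}.
Hess-Childs and Rowan \cite{HR} found drifts of negative regularity with a unique weak solution
and no strong one. Luo and Zhao \cite{LZ} found such a drift in $\mL^d_\infty$. Their drift
has a large norm and does not belong to $\uni$.

We answer both questions and determine the exact range of exponents. Put
$$\sI:=\big\{(p,q)\in[1,\infty]^2:\ p>d,\ \tfrac dp+\tfrac2q\le1\big\}.$$
Our standing assumption involves no continuity:
\begin{enumerate}[{\bf (H$^\sigma$)}]
\item There is $c_0\ge1$ with $c_0^{-1}|\xi|^2\le|\sigma(t,x)\xi|^2\le c_0|\xi|^2$ for all $t,x,\xi$.
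\end{enumerate}

\begin{theorem}\label{T1}
Assume {\bf (H$^\sigma$)}, $\nabla\sigma\in\tL^{p_1}_{q_1}$ and $b\in\tL^{p_2}_{q_2}$, where
$(p_i,q_i)\in\sI$, $i=1,2$. Then for every $x$, \eqref{SDE} has a strong solution $X_t(x)$,
and every solution starting from $x$ coincides with it. In addition:
\begin{enumerate}[(i)]
\item (Krylov's estimate) If $p,q\in(1,\infty)$ and $\frac dp+\frac2q<2$, there is $C$ such that for all
$x$, $f$ and $0\le t_0<t_1\le T$,
\begin{equation}\label{Kry}
\E\Big(\int_{t_0}^{t_1}|f(t,X_t(x))|\dif t\,\Big|\,\sF_{t_0}\Big)\le C\|f\1_{[t_0,t_1]}\|_{\tL^p_q}.
\end{equation}
\item (Weak differentiability) For each $t$, the map $x\mapsto X_t(x)$ is a.s.\ weakly differentiable,
and for every $k\ge1$,
\begin{equation}\label{Grad}
\sup_{t\le T}\sup_z\int_{B_1(z)}\E|\nabla X_t(x)|^k\dif x<\infty.
\end{equation}
\item (Derivative formula) For $t\in(0,T]$, $v\in\R^d$, bounded Borel $\varphi$ and almost all $x$,
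$$\nabla_v\E\varphi(X_t(x))=\frac1t\,\E\Big(\varphi(X_t(x))\int_0^t
\big\langle\sigma^{-1}(s,X_s(x))\nabla_vX_s(x),\dif W_s\big\rangle\Big).$$
\end{enumerate}
If $d\ge3$, the condition on $\nabla\sigma$, on $b$, or on both may be replaced by membership in
$\uni$. When this is done for $b$, uniqueness holds among solutions satisfying \eqref{Kry}.
\end{theorem}

\begin{remark}\rm
For non-localized spaces, strong existence, Sobolev bounds and conditional uniqueness are
contained in \cite[Theorem 1.2]{LZ}. The main new point of Theorem \ref{T1} is uniqueness
among \emph{all} solutions in the whole of $\sI$, which we obtain together with the derivative
formula and in localized spaces. The bound \eqref{Grad} is weaker than the subcritical bound
$\sup_x\E\sup_t|\nabla X_t(x)|^k<\infty$ of \cite{XXZZ}, but that bound fails in $\sI$. Indeed, take
$T=\frac12$, $\sigma=I$ and $b=t^{-1/2}|\log t|^{-1}\sin(x_1/\sqrt t)\,e_2\in\mL^\infty_2$. Then
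$\E\,\p_1X^2_T(x)=e^{-1/2}\int_0^T\frac{\cos(x_1/\sqrt t)}{t|\log t|}\dif t$, which tends to
infinity as $x_1\to0$.
\end{remark}

At the endpoint $(d,\infty)$, the restriction to solutions satisfying \eqref{Kry} cannot be removed.

\begin{theorem}\label{T2}
Let $\sigma=I$, $T=1$ and $\eps>0$. There is a divergence-free $b\in C([0,1];L^d(\R^d))$ with
$\sup_t\|b(t)\|_d\le\eps$ and $b(t,\cdot)\in C_c^\infty$ for each $t$, with the following property.
For every $x\in\R^d$ and every $v\in\mathbb Z^d$, \eqref{SDE} has a strong solution with
$$X_1=x+W_1+v.$$
In particular, pathwise uniqueness and uniqueness in law fail from every starting point.
\end{theorem}

So the question of R\"ockner and Zhao has a positive answer for $q<\infty$ and a negative answer
for $C([0,T];L^d)$. The Krylov condition in \cite[Theorem 1.4]{XXZZ} and in \cite{LZ} is also
indispensable, however small the drift is.

\begin{theorem}\label{T3}
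Let $T=1$, $x=0$ and $(p,q)\in[1,\infty]^2\setminus\sI$.
\begin{enumerate}[(i)]
\item For $\sigma=I$ and some $b\in\tL^p_q$, \eqref{SDE} has two strong solutions with different laws.
\item For $b=0$ and some $\sigma$ that satisfies {\bf (H$^\sigma$)}, is $\frac12$-H\"older in $x$ uniformly
in $t$, and has $\nabla\sigma\in\mL^p_q$, pathwise uniqueness fails and there is no strong solution.
\end{enumerate}
\end{theorem}

Part (i) is new for $p=d$; for $p\ne d$ see \cite{GG,LR}. Theorems \ref{T1} and \ref{T3} give
the classification.

\begin{corollary}
Pathwise uniqueness holds for all $(\sigma,b)$ with {\bf (H$^\sigma$)},
$\nabla\sigma\in\tL^{p_1}_{q_1}$ and $b\in\tL^{p_2}_{q_2}$ if and only if $(p_1,q_1)$ and $(p_2,q_2)$
both belong to $\sI$.
\end{corollary}

Finally, the condition $d\ge3$ in the last part of Theorem \ref{T1}, and in \cite{Kr21}, is
necessary for both coefficients. We identify $\R^2$ with $\mathbb C$.

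\begin{theorem}\label{T4}
Let $d=2$. In each of the following two cases, for every $x\in\R^2$ and $T>0$, \eqref{SDE} has a
solution that is unique in law, but pathwise uniqueness fails and there is no strong solution.
\begin{enumerate}[(i)]
\item $\sigma=I$, and $b\in L^2(\R^2)$ is compactly supported, smooth off the origin, and given near
the origin by
$$b(x)=\Big(\frac{i}{s^{2/3}}-\frac2s\Big)\frac{x}{|x|^2},\qquad s=\log\frac1{|x|}.$$
\item $b=0$, and $\sigma$ is a certain time-independent matrix with {\bf (H$^\sigma$)},
$\nabla\sigma\in L^2(\R^2)$ and $\sigma\sigma^*$ uniformly continuous.
\end{enumerate}
\end{theorem}

After adding free coordinates, the drift in (i) satisfies
$\sup_zr^{2-d}\int_{B_r(z)}|b|^2\to0$ as $r\to0$ in any dimension. Hence the Morrey exponent
$2+\eps$ in the strong existence theorems of \cite{Kr22,KM} cannot be lowered to $2$.

The uniqueness in Theorem \ref{T1} comes from an occupation estimate in $\mL^p_q$,
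$\frac dp+\frac1q<1$, which holds for any drift of finite variation (Lemma \ref{Locc}). For existence
we use energy estimates for the moments of $\nabla X$, an idea of \cite{BFGM} that is also used in
\cite{LZ}. Differentiating along a path of coefficients replaces the usual compactness
argument. Theorem \ref{T2} is proved by a pathwise form of convex integration, related to
\cite{MS,LR} and to the concentration of errors in time in \cite{CL}. Its $n$-th step uses a drift
of norm $c_n$ and reduces the error by a fraction of order $c_n^2$. We take $c_n\to0$ with
$\sum c_n^2=\infty$. Theorems \ref{T3}(ii) and \ref{T4} rest on the separation of nearby solutions,
as do \cite{LJR,HR,LZ}. We prove this separation with explicit Lyapunov functions.

Section 2 contains analytic tools and Section 3 the energy estimates. Sections 4--7 prove
Theorems \ref{T1}, \ref{T2}, \ref{T3} and \ref{T4}, in this order. Our notation is as follows.
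\begin{itemize}
\item $C$ and $c$ are positive constants that may change from line to line.
\item Repeated indices are summed, and $\int$ without limits is over $\R^d$.
\item $\chi\in C_c^\infty(B_2;[0,1])$ equals $1$ on $B_1$, and $\chi_R(x):=\chi(x/R)$.
\end{itemize}

\section{Preliminaries}

If $(p,q)\in\sI$, we may decrease $q$ and assume that $\frac dp+\frac2q=1$, so that
$2\le q<\infty$. We do so for $(p_i,q_i)$ throughout. Every $f\in\uni$ is the sum of a bounded
function and a function that is arbitrarily small in $\tL^d_\infty$.

Let $\mW^p_q$ be the Banach space of all $u$ with $u,\p_tu,\nabla^2u\in\mL^p_q$ and $u(T)=0$. We
say that a symmetric, bounded, uniformly elliptic matrix $a$ is VMO$_x$ if
$$\lim_{r\to0}\ \sup_{t,z}\ r^{-d-2}\int_t^{t+r^2}\!\!\int_{B_r(z)}|a(s,x)-a_{z,r}(s)|\dif x\dif s=0,$$
where $a_{z,r}(s)$ is the mean of $a(s,\cdot)$ over $B_r(z)$. The next result is due to Dong and
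Kim \cite{DK}.

\begin{lemma}\label{LDK}
Let $a$ be {\rm VMO}$_x$ and $p,q\in(1,\infty)$. For each $g\in\mL^p_q$ there is a unique
$u=\mathcal Gg\in\mW^p_q$ with $\p_tu+a^{ij}\p_{ij}u+g=0$, and $\mathcal G:\mL^p_q\to\mW^p_q$ is bounded.
\end{lemma}

The restriction of $\mathcal Gg$ to $[t,T]$ depends only on the restriction of $g$ to $[t,T]$.
The method of continuity, applied in the intersection of two such spaces, shows that
$\mathcal Gg$ does not depend on $(p,q)$.

\begin{lemma}\label{Lemb}
Let $\bar p,\bar q\in(1,\infty)$ and $u\in\mW^{\bar p}_{\bar q}$.
\begin{enumerate}[(i)]
\item For $j=0,1$, if $\frac d{\bar p}+\frac2{\bar q}<2-j$, then
$\|\nabla^ju\|_\infty\le C\|u\|_{\mW^{\bar p}_{\bar q}}$.
\item If $\frac dp+\frac2q=1$, $\bar p\le p$ and $\bar q<q<\infty$, then
$\|b\cdot\nabla u\|_{\mL^{\bar p}_{\bar q}}\le C\|b\|_{\mL^p_q}\|u\|_{\mW^{\bar p}_{\bar q}}$.
\end{enumerate}
\end{lemma}
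\begin{proof}
Write $u(t)=\int_t^Te^{(s-t)\Delta}g(s)\dif s$ with $g=-(\p_t+\Delta)u$. Part (i) follows from the heat
kernel bounds and H\"older's inequality. For (ii) let $\frac1r=\frac1{\bar p}-\frac1p$. Then
$$\|\nabla u(t)\|_r\le C\int_t^T(s-t)^{\frac1q-1}\|g(s)\|_{\bar p}\dif s.$$
By the Hardy--Littlewood--Sobolev inequality, $\|\nabla u\|_{\mL^r_l}\le C\|g\|_{\mL^{\bar p}_{\bar q}}$ with
$\frac1l=\frac1{\bar q}-\frac1q$. H\"older's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{Locc}
Let $a$ be {\rm VMO}$_x$ and let $\tau\le T$ be a stopping time. Let $X$ be an It\^o process on
$[s,\tau]$ with $\dif\langle X\rangle_t=2a(t,X_t)\dif t$ and with a drift $\beta$ such that
$\int_s^\tau|\beta_t|\dif t\le N$. If $p,q\in(1,\infty)$ and $\frac dp+\frac1q<1$, then
\begin{equation}\label{occ}
\E\int_s^\tau|f(t,X_t)|\dif t\le C(1+N)\|f\|_{\mL^p_q}.
\end{equation}
\end{lemma}
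\begin{proof}
For $p=q=d+1$, and with a constant depending on $N$, this is Krylov's classical estimate for
semimartingales; see \cite[Section 1.1]{Kr26}. It justifies It\^o's formula below.

We may assume that $f\ge0$ is bounded, has compact support, and $\|f\|_{\mL^p_q}=1$. Put
$\lambda(t):=\|f(t)\|_p^q$, $f_0:=f\1_{\{f>\lambda(t)\}}$ and $p_0:=p(1-\frac1q)>d$. Then
$$f\le\lambda+f_0,\qquad\int_0^T\lambda\,\dif t=1,\qquad
\|f_0(t)\|_{p_0}^{p_0}\le\lambda(t)^{p_0-p}\|f(t)\|_p^p=1$$
whenever $\lambda(t)>0$. Choose $q_0<\infty$ with $\frac d{p_0}+\frac2{q_0}<1$. The function
$u=\mathcal Gf_0$ lies in $\mW^{p_0}_{q_0}\cap\mW^{d+1}_{d+1}$, and
$\|u\|_\infty+\|\nabla u\|_\infty\le C$ by Lemma \ref{Lemb}(i). It\^o's formula gives
$\E\int_s^\tau f_0(t,X_t)\dif t\le2\|u\|_\infty+N\|\nabla u\|_\infty$.
\end{proof}

We say that $h\ge0$ has property {\bf (F)} if for every $\eps>0$ there is $G=G_\eps\ge0$ such
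that, for almost all $t$ and all $\phi\in H^1(\R^d)$,
\begin{equation}\label{F}
\int h(t)^2\phi^2\le\eps\int|\nabla\phi|^2+\int G(t)\phi^2,\qquad
\sup_x\int_0^T(G+|\nabla G|)\dif t\le C_\eps.
\end{equation}
This is a localized version of form-boundedness. It is preserved by sums. By Jensen's
inequality it is also preserved, with the same $C_\eps$, by space-time mollification.

\begin{lemma}\label{LF}
Under the assumptions of Theorem \ref{T1}, $1+|b|+|\nabla\sigma|$ has property {\bf (F)}.
\end{lemma}
\begin{proof}
Let $\zeta_z$, $z\in\mathbb Z^d$, be the translates of a function in $C_c^\infty$ with
$\sum_z\zeta_z^2=1$. Suppose that $h\in\tL^p_q$ with $q=\frac{2p}{p-d}<\infty$, and let $H_z(t)$ be the
$L^p$-norm of $h(t)$ on the support of $\zeta_z$. By the H\"older, Gagliardo--Nirenberg and Young
inequalities,
$$\int h^2\zeta_z^2\phi^2\le CH_z^2\|\nabla(\zeta_z\phi)\|_2^{2d/p}\|\zeta_z\phi\|_2^{2-2d/p}
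\le\frac\eps2\|\nabla(\zeta_z\phi)\|_2^2+C_\eps H_z^q\|\zeta_z\phi\|_2^2.$$
Summing over $z$ gives \eqref{F} with $G=C_\eps\sum_z(1+H_z^q)\zeta_z^2$. For $d\ge3$ and a function
in $\uni$, apply Sobolev's inequality in the same way to its small part. Its bounded part only
adds a constant to $G$.
\end{proof}

\section{Energy estimates for the approximating equations}

Let $w_z(x):=\exp(-\sqrt{1+|x-z|^2})$. The next lemma is applied only to smooth bounded systems,
for which the integrations by parts are legitimate.

\begin{lemma}\label{Len}
Let $a$ be symmetric, bounded and uniformly elliptic, and let $h\ge1$ have property {\bf (F)}.
Let $r\ge2$ be an even integer, and let $w\equiv1$ or $w=w_z$. Suppose that the vector-valued function
$V$ satisfies
\begin{equation}\label{sys}
\begin{gathered}
\p_tV=\p_i(a^{ij}\p_jV+F^i)+H,\\
|F|\le Kh|V|,\qquad|H|\le Kh(|\nabla V|+h|V|)+S.
\end{gathered}
\end{equation}
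Then there is a weight $\omega(t,x)$ with $cw\le\omega\le w$ such that
$$\frac{\dif}{\dif t}\int|V|^r\omega+c\int(|\nabla V|^2+h^2|V|^2)|V|^{r-2}\omega\le r\int S|V|^{r-1}\omega.$$
The constant $c$ depends only on the dimensions, the ellipticity, $K$, $r$, $T$ and $(C_\eps)$.
\end{lemma}
\begin{proof}
Let $\omega=we^{-\Lambda}$, and let $\mathcal D$ be the second integral on the left. Multiply
\eqref{sys} by $r|V|^{r-2}V\omega$, integrate by parts and use Young's inequality:
\begin{align*}
\frac{\dif}{\dif t}\int|V|^r\omega+2c\mathcal D+\int|V|^r\omega\,\p_t\Lambda
\le{}&C_1\int(h^2+|\nabla\log\omega|^2)|V|^r\omega\\
&+r\int S|V|^{r-1}\omega,
\end{align*}
where $c$ and $C_1$ do not depend on $\Lambda$. Apply \eqref{F} to $\phi=|V|^{r/2}\omega^{1/2}$ with
$\eps=c/(C_1r^2)$. The first term on the right is then at most
$$c\mathcal D+\int\big(C_1G+(C_1+c)|\nabla\log\omega|^2\big)|V|^r\omega.$$
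Take $\Lambda=C_1\int_0^tG\,\dif s+C_2t$. By \eqref{F}, $\nabla\log\omega$ is bounded independently of
$C_2$, so it suffices to choose $C_2$ large.
\end{proof}

Now let $\sigma,b$ be as in Theorem \ref{T1}. Extend them by $I$ and $0$ for $t\notin[0,T]$, and let
$\sigma_n,b_n$ be their convolutions with space-time mollifiers $\varrho_n$. Since $\sigma_n$ may
be singular, we add independent noise. Fix a smooth function $\eta$ of the determinant that equals
$1$ on singular matrices and $0$ on matrices satisfying {\bf (H$^\sigma$)}. For $n,m\in\mathbb N$ and
$\theta\in[0,1]$ put
\begin{gather*}
\mathsf b:=(1-\theta)b_n+\theta b_m,\qquad\mathsf s:=(1-\theta)\sigma_n+\theta\sigma_m,\\
\Sigma:=\big(\mathsf s,\ \cos(\tfrac{\pi\theta}2)\eta(\mathsf s)I,\ \sin(\tfrac{\pi\theta}2)\eta(\mathsf s)I\big).
\end{gather*}
These coefficients are smooth and bounded, and $\mathsf a:=\frac12\Sigma\Sigma^*$ is elliptic uniformly
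in $n,m,\theta$. Let $B,B'$ be Brownian motions such that $W,B,B'$ are independent. Let
$\mathsf X_{s,t}(x)$ be the flow of $\dif\mathsf X=\mathsf b\,\dif t+\Sigma\,\dif(W,B,B')$, and
$\mathsf X_t:=\mathsf X_{0,t}$. For $\theta=0$ this flow depends only on $n$ and $(W,B)$, and we write it as
$X^n(W,B)$. For $\theta=1$ it equals $X^m(W,B')$.

A dot denotes $\p_\theta$. Put $e:=|\dot{\mathsf b}|+|\dot\Sigma|$ and
$h:=1+(|b|+|\nabla\sigma|)*(\varrho_n+\varrho_m)$. By Lemma \ref{LF}, $h$ has property {\bf (F)}
uniformly in $n,m$. Since $|\eta(\mathsf s)|\le C|\mathsf s-\sigma|$, we have
\begin{equation}\label{err}
|\mathsf b|+|\nabla\Sigma|+e\le Ch,\qquad\lim_{n,m\to\infty}\sup_\theta\int_0^T\!\!\int e^2w_0=0.
\end{equation}
All constants in the rest of this section are independent of $n,m,\theta$.

\begin{lemma}\label{LK}
The process $\mathsf X$ satisfies \eqref{Kry}. Moreover, there is $\vartheta_0>0$ such that
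$\E|\mathsf X_t(x)-\mathsf X_s(x)|^k\le C_k|t-s|^{k\vartheta_0}$ for all $k\in\mathbb N$.
\end{lemma}
\begin{proof}
The density $\rho_t$ of $\mathsf X_{s,t}(x)$ solves
$\p_t\rho=\p_i(\mathsf a^{ij}\p_j\rho+(\p_j\mathsf a^{ij}-\mathsf b^i)\rho)$, which has the form \eqref{sys} with
$H=0$. Nash's inequality for $\rho^{r/2}$, H\"older's inequality and $\|\rho\|_1=1$ give
$$\Big(\int\rho^r\Big)^{1+\frac2{d(r-1)}}\le C\int|\nabla\rho^{r/2}|^2.$$
By Lemma \ref{Len} with $w\equiv1$, the function $y=\int\rho^r\omega$ therefore satisfies
$y'\le-cy^{1+2/(d(r-1))}$. Hence $\|\rho_t\|_r\le C(t-s)^{-\frac d2(1-\frac1r)}$ for even $r$, and by
interpolation for all $r<\infty$. Let $\vartheta:=1-\frac d{2p}-\frac1q>0$. H\"older's inequality and
the strong Markov property give, for every stopping time $\tau$,
\begin{equation}\label{K0}
\E\Big(\int_{\tau\wedge T}^{(\tau+\delta)\wedge T}|f(t,\mathsf X_t)|\dif t\,\Big|\,\sF_\tau\Big)
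\le C\delta^\vartheta\|f\|_{\mL^p_q}.
\end{equation}

Let $\tau_0=t_0$, and let $\tau_{k+1}$ be the first time after $\tau_k$ at which
$|\mathsf X_t-\mathsf X_{\tau_k}|=1$. If the integral in \eqref{K0} starts at $\tau_k$ and is stopped at
$\tau_{k+1}$, then the norm may be replaced by that of $\tL^p_q$. The drift $\mathsf b$ is bounded in
$\tL^p_q$ for some admissible pair $(p,q)$. Hence
$\bP(\tau_{k+1}\le(\tau_k+\delta)\wedge T\,|\,\sF_{\tau_k})\le\frac12$ for some fixed $\delta>0$.
It follows that $\bP(\tau_k<T\,|\,\sF_{t_0})$ decays geometrically in $k$. Summing over $k$, we obtain
\eqref{Kry} with the additional factor $(t_1-t_0)^\vartheta$. Iterating this bound for $f=\mathsf b$
controls all moments of $\int_s^t|\mathsf b|\dif r$. Burkholder's inequality then gives the last assertion.
\end{proof}

\begin{lemma}\label{LD}
For all $k\in\mathbb N$, $z\in\R^d$ and $t\le T$,
\begin{equation}\label{der}
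\int\E|\nabla\mathsf X_t|^{2k}w_z\le C_k,\qquad
\int\big(\E|\dot{\mathsf X}_t|^2\big)^2w_0\le C\Big(\int_0^T\!\!\int e^2w_0\Big)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $t$ and put $P(s,x,y):=\E|\nabla\mathsf X_{s,t}(x)y+\dot{\mathsf X}_{s,t}(x)|^{2k}$. This is a polynomial
in $y$ of degree $2k$. It solves the backward equation of the flow and its linearization,
$$\p_sP+\mathsf a^{ij}\p_{ij}P+\mathsf b^i\p_iP+\mu^i\p_{y_i}P+\Sigma^{il}\nu^{jl}\p_i\p_{y_j}P
+\tfrac12\nu^{il}\nu^{jl}\p_{y_i}\p_{y_j}P=0,$$
where $\mu=y_j\p_j\mathsf b+\dot{\mathsf b}$, $\nu=y_j\p_j\Sigma+\dot\Sigma$ and $P(t,x,y)=|y|^{2k}$. Write
$\mathsf a^{ij}\p_{ij}P$ in divergence form, and use
$$y_j(\p_j\mathsf b^i)\p_{y_i}P=\p_j(\mathsf b^iy_j\p_{y_i}P)-\mathsf b^iy_j\p_{y_i}\p_jP.$$
By \eqref{err}, after reversal of time, the vector $V(s,x)$ of coefficients of $P$ solves a system
\eqref{sys} with $S=0$. Lemma \ref{Len} gives, for every even $r$,
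\begin{equation}\label{V}
\int|V(0)|^rw_z+\int_0^t\!\!\int(|\nabla V|^2+h^2|V|^2)|V|^{r-2}w_z\le C.
\end{equation}
The part of $P$ of degree $2k$ is $\E|\nabla\mathsf X_{s,t}y|^{2k}$, so the first bound follows.

Now let $k=1$, and let $U$ collect the coefficients of degree at most one, so that $U(t)=0$. Every
term of the equation that lowers the degree in $y$ contains $\dot{\mathsf b}$ or $\dot\Sigma$. Thus $U$
solves a system \eqref{sys} with $S=Ce(|\nabla V|+h|V|)$. By Lemma \ref{Len} with $r=2$ and
\eqref{V} with $r=4$,
$$\int|U(0)|^2w_0\le C\int_0^t\!\!\int e(|\nabla V|+h|V|)|V|w_0\le C\Big(\int_0^T\!\!\int e^2w_0\Big)^{1/2}.$$
The constant term of $P(0,x,\cdot)$ is $\E|\dot{\mathsf X}_t(x)|^2$, which gives the second bound.
\end{proof}

\section{Critical line: Proof of Theorem \ref{T1}}

\emph{Step 1: Existence, (i) and (ii).} Integrating the second bound of \eqref{der} in $\theta$ and
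using \eqref{err}, we get
$$\lim_{n,m\to\infty}\sup_{t\le T}\int\E|X^n_t(W,B)-X^m_t(W,B')|^2w_0=0.$$
The first bound, Morrey's inequality and Lemma \ref{LK} give, for $k>d$ and $|x-y|\le1$,
$$\E|X^n_t(x)-X^n_s(y)|^k\le C_k\big(|x-y|^{k-d}+|t-s|^{k\vartheta_0}\big).$$
By Kolmogorov's criterion, $X^n(W,B)$ and $X^n(W,B')$ therefore converge in probability, locally
uniformly in $(t,x)$, to one continuous field $X$. This field is adapted to $(W,B)$ and also to
$(W,B')$. By independence it is adapted to $W$. Estimate \eqref{Kry} passes to the limit, and
\eqref{Grad} follows from \eqref{der} by weak compactness.

Suppose that $g_n\to g$ locally in $\mL^p_q$, for a pair $(p,q)$ as in (i). Approximating $g$ by
continuous functions and using \eqref{Kry}, we get
\begin{equation}\label{conv}
\int_0^T|g_n(t,X^n_t)-g(t,X_t)|\dif t\to0\quad\text{in probability}.
\end{equation}
This applies to $b_n\to b$ and to the bounded sequences $\sigma_n\to\sigma$ and $\eta(\sigma_n)\to0$.
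Hence $X_t(x)$ solves \eqref{SDE}.

\smallskip
\emph{Step 2: Proof of (iii).} Let $\Sigma_n=(\sigma_n,\eta(\sigma_n)I)$ and
$\Gamma_n=\Sigma_n^*(\Sigma_n\Sigma_n^*)^{-1}$. For $\varphi\in C^1_b$, the classical formula \cite{EL} reads
$$\nabla_v\E\varphi(X^n_t)=\frac1t\,\E\Big(\varphi(X^n_t)\int_0^t
\big\langle\Gamma_n(s,X^n_s)\nabla_vX^n_s,\dif(W,B)_s\big\rangle\Big).$$
By \eqref{conv}, $\Gamma_n(s,X^n_s)$ converges boundedly and in measure to the matrix with blocks
$\sigma^{-1}(s,X_s)$ and $0$. Also $\nabla X^n\to\nabla X$ weakly in $L^2(B_R\times[0,T]\times\Omega)$ for
every $R$. So the integrands converge weakly in this space, and the stochastic integrals converge
weakly in $L^2(B_R\times\Omega)$. Since $\varphi(X^n_t)$ converges strongly, (iii) holds in the sense of
distributions in $x$. A monotone class argument extends it to bounded Borel $\varphi$.

\smallskip
\emph{Step 3: Uniqueness in law.} Put $a_R:=\frac12\chi_R\sigma\sigma^*+(1-\chi_R)I$ and $b_R:=\chi_Rb$.
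By Poincar\'e's inequality, the mean oscillation of $a_R$ over a parabolic cylinder is bounded by
a constant times the critical norm of $\nabla a_R$ on that cylinder. This norm tends to zero uniformly
with the radius, so $a_R$ is VMO$_x$. Let $\mathcal G$ be the operator of Lemma \ref{LDK} for $a_R$.

Let $b\in\tL^{p_2}_{q_2}$. Since $\frac d{p_2}+\frac1{q_2}=1-\frac1{q_2}<1$, we can choose finite
$\bar p\le p_2$ and $1<\bar q<q_2$ with $\frac d{\bar p}+\frac1{\bar q}<1$. By Lemma \ref{Lemb}(ii), the
operator $\mathcal Kg:=b_R\cdot\nabla\mathcal Gg$ is bounded on $\mL^{\bar p}_{\bar q}$, and
$\|\1_J\mathcal K\|\le C\|\1_Jb_R\|_{\mL^{p_2}_{q_2}}\le\frac12$ for all sufficiently short time intervals $J$.
Solving backward in time over a partition, we see that $1-\mathcal K$ is invertible. So for
$f\in C_c^\infty$ there is $u_R\in\mW^{\bar p}_{\bar q}$ with
$$\p_tu_R+a_R^{ij}\p_{ij}u_R+b_R\cdot\nabla u_R+f=0.$$

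Let $X$ be \emph{any} solution starting from $x$ at time $s$. Let $\tau_R$ be its exit time from $B_R$,
capped at $T$, and let $\tau_{R,N}:=\tau_R\wedge\inf\{t:\int_s^t|b(r,X_r)|\dif r\ge N\}$. Apply It\^o's
formula up to $\tau_{R,N}$ to smooth approximations of $u_R$ in $\mW^{\bar p}_{\bar q}$. Lemmas
\ref{Lemb} and \ref{Locc} allow us to pass to the limit. Letting $N\to\infty$ afterwards, we obtain
\begin{equation}\label{rep}
u_R(s,x)=\E\int_s^{\tau_R}f(t,X_t)\dif t+\E\,u_R(\tau_R,X_{\tau_R}).
\end{equation}
By Step 1, the equation with coefficients $(\sqrt{2a_R},b_R)$ has a solution from each $(s,x)$.
For this solution the same argument gives \eqref{rep} with $T$ in place of $\tau_R$. Hence
$|u_R|\le T\|f\|_\infty$. As $u_R(T)=0$ and $\bP(\tau_R<T)\to0$, it follows from \eqref{rep} that
$$\E\int_s^Tf(t,X_t)\dif t=\lim_{R\to\infty}u_R(s,x).$$
Thus all solutions from $(s,x)$ have the same one-dimensional marginals. The standard
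conditioning argument \cite[Theorem 6.2.3]{SV} gives uniqueness in law.

If $d\ge3$ and $b\in\uni$, choose instead $\bar p<d$ and $\bar q<\infty$ with
$\frac d{\bar p}+\frac2{\bar q}<2$. To bound $\1_J\mathcal K$, use Sobolev's inequality for the small part of
$b_R$, and Lemma \ref{Lemb}(ii) with $q>\bar q$ for its bounded part. The assumed estimate
\eqref{Kry}, which is preserved by conditioning, takes the place of Lemma \ref{Locc}.

\smallskip
\emph{Step 4: Pathwise uniqueness.} We use Cherny's observation \cite{Ch}. The process
$W=\int\sigma^{-1}(t,X_t)(\dif X_t-b(t,X_t)\dif t)$ is a functional of $X$, so the law of $(X,W)$ is
unique. One solution has the form $X=\Phi(W)$, and therefore every solution equals $\Phi(W)$. \qed

\smallskip
Step 4 also shows that if uniqueness in law holds and pathwise uniqueness fails, then there is no
strong solution. We use this in Sections 6 and 7.

\section{Endpoint case: Proof of Theorem \ref{T2}}

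We start from a process that solves the equation except for one jump. We then replace each jump by
many small jumps, and let a small drift perform part of the displacement.

\subsection{Pulses}
Take a divergence-free $u\in C_c^\infty(\R^d;\R^d)$ that equals $e_1$ on $B_1$, and
$0\le\phi\in C_c^\infty((0,1))$ with integral one. Put $\psi(t,x):=\phi(t)u(x/L)$. For
$\alpha\in(0,1]$ let
$$\dif\xi_t=\alpha\psi(t,\xi_t)\dif t+\dif W_t,\qquad\xi_0=0.$$
Then $|\xi_t|\le\|u\|_\infty+|W_t|$. So we can fix $L$ and $K_0\ge1$ such that
$\E\,\xi_1\cdot e_1\ge\alpha/2$ and $\E|\xi_1|^2\le K_0$ for all $\alpha$. Set $\lambda:=2K_0/\alpha$ and
$\eps_\alpha:=\alpha^2/(8K_0)$. By concavity of the square root,
$|\lambda e_1-\xi|\le\lambda-\xi\cdot e_1+|\xi|^2/(2\lambda)$. Hence
\begin{equation}\label{gain}
\E|\lambda e_1-\xi_1|\le\lambda-\alpha/4=(1-\eps_\alpha)\lambda.
\end{equation}

For $y\ne y'$ let $r=|y'-y|/\lambda$, and let $O$ be a rotation taking $e_1$ to the direction of $y'-y$.
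The \emph{pulse} from $y$ to $y'$ on the time interval $[s,s+r^2]$ is the field
$$\pi(t,x):=\frac\alpha r\,O\psi\Big(\frac{t-s}{r^2},\frac{O^{-1}(x-y)}r\Big).$$
It is divergence-free, it is supported within distance $Cr$ of $y$, and it vanishes near both ends of its
time interval. By scaling and \eqref{gain}, the solution $Y$ with drift $\pi$ and $Y_s=y$ satisfies
\begin{equation}\label{pulse}
\begin{gathered}
\E|Y_{s+r^2}-y'|\le(1-\eps_\alpha)|y'-y|,\qquad\text{and}\\
\sup_t\|\pi(t)\|_d\le C\alpha,\qquad\int_0^1\|\pi(t)\|_\infty\dif t\le C\eps_\alpha|y'-y|.
\end{gathered}
\end{equation}

\subsection{The iteration}
Let $\zeta$ be an integrable random variable, independent of $W$, that takes every value in $\mathbb Z^d$ with
positive probability. For $t\in[\frac12,1]$ let $\mathscr G_t$ be generated by $\zeta$ and
$W|_{[1/2,t]}$. A \emph{stage} is a triple $(b,X,U)$ with the following properties.
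\begin{itemize}
\item $U\subset[\frac12,1)$ is a finite union of disjoint intervals $[t_i,t_i+\delta_i)$.
\item $b\in C_c^\infty((\frac12,1)\times\R^d)$ is divergence-free, and $b(t,\cdot)=0$ for $t\in U$.
\item $X$ is $(\mathscr G_t)$-adapted, $X_{1/2-}:=W_{1/2}$, and with integrable jumps $J_i$,
$$X_t=W_t+\int_{1/2}^tb(s,X_s)\dif s+\sum_{t_i\le t}J_i.$$
\end{itemize}
The \emph{error} of the stage is $\Theta:=\sum_i\E|J_i|$.

\begin{lemma}\label{Lstep}
Given a stage $(b,X,U)$, $\alpha\in(0,1]$ and $\delta>0$, there is a stage $(b',X',U')$ such that
$U'\subset U$, $|U'|\le\delta$, $b'=b$ and $X'=X$ at all times outside $U$, and
\begin{gather*}
\sup_t\|b'(t)-b(t)\|_d\le C\alpha,\qquad\Theta'\le(1-\eps_\alpha)\Theta+\delta,\\
\E\int_U|b'(t,X'_t)|\dif t\le C\eps_\alpha\Theta+\delta.
\end{gather*}
Here $C$ depends only on $\psi$ and $K_0$.
\end{lemma}
\begin{proof}
We treat each interval $[t_0,t_0+\delta_0)$ of $U$ separately. Let $J$ be the jump at $t_0$, and let
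$\delta'>0$. Choose a partition $E_1,\dots,E_N\in\mathscr G_{t_0}$ of $\Omega$ and points $y_k,y'_k$ with
\begin{equation}\label{disc}
\sum_k\E\,\1_{E_k}\big(|X_{t_0-}-y_k|+|X_{t_0}-y'_k|\big)<\delta'.
\end{equation}
Then $\sum_k\bP(E_k)|y'_k-y_k|\le\E|J|+\delta'$. Since $d\ge2$, we may perturb the $2N$ points so that they
are distinct and no three are collinear.

Divide the segment $[y_k,y'_k]$ into $m$ equal pieces. Run the $m$ pulses along these pieces one
after another, and call the time interval that they fill $I_k$. Place $I_1,\dots,I_N$ consecutively,
starting at $t_0$ and ending at some $t_*$. Each pulse lasts $O(m^{-2})$, so $t_*-t_0=O(1/m)<\delta_0$
for large $m$. Let $b'$ be $b$ plus all these pulses. At most one pulse acts at any time, so the
bound on $\|b'(t)-b(t)\|_d$ follows from \eqref{pulse}.

On $E_k$, let $X'$ follow the equation with drift $b'$ during $[t_0,t_*]$, except for the following
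jumps, which are added up if they occur at the same time:
\begin{enumerate}[(a)]
\item at $t_0$ it jumps to $y_k$;
\item at the beginning of $I_k$ it jumps to $y_k$ again;
\item at the end of each pulse in $I_k$ it jumps to the target of that pulse;
\item at $t_*$ it jumps to $X_{t_*}=X_{t_0}+W_{t_*}-W_{t_0}$.
\end{enumerate}
From $t_*$ until $t_0+\delta_0$ we set $X'=X$. The increments of $W$ after $t_0$ are independent of $E_k$.
So by \eqref{pulse} the jumps (c) have total mean size at most $(1-\eps_\alpha)(\E|J|+\delta')$.
The integral of $|b'(t,X'_t)|$ over $I_k$ on $E_k$, summed over $k$, has mean at most
$C\eps_\alpha(\E|J|+\delta')$.

Consider the remaining time $[t_0,t_*]\setminus I_k$ on $E_k$. There $X'$ starts from $y_k$ or from
$y'_k$. These points are at a positive distance from the other segments, while the pulses in
$I_l$ are supported within $O(1/m)$ of the $l$-th segment. So $X'$ meets none of these pulses unless
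$W$ oscillates by a fixed positive amount on $[t_0,t_*]$. The probability of this tends to zero as
$m\to\infty$. In any case $\int_{t_0}^{t_*}\|b'(t)\|_\infty\dif t\le C\sum_l|y'_l-y_l|$ for all $m$. Hence the
integral of $|b'(t,X'_t)|$ over the remaining time tends to zero in mean. With \eqref{disc}, this
shows that the jumps (a), (b), (d) have total mean size at most $\delta'+o(1)$.

Choose $\delta'$ small and then $m$ large. The new jumps occur at finitely many deterministic
times, and $b'$ vanishes just after each of them. Let $U'$ consist of sufficiently short intervals
starting at these times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Start with $b_0=0$, $X^0_t=W_t+\zeta$ and $U_0=[\frac12,\frac34)$. Apply Lemma \ref{Lstep} repeatedly with
$\alpha_n=\alpha_0/\sqrt{n+1}$ and $\delta=2^{-n}$. This gives stages $(b_n,X^n,U_n)$ with errors
$\Theta_n$. Since $\Theta_{n+1}\le(1-\eps_{\alpha_n})\Theta_n+2^{-n}$, the sequence $\Theta_n$ converges and
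$\sum_n\eps_{\alpha_n}\Theta_n<\infty$. Since $\sum_n\eps_{\alpha_n}=\infty$, its limit is zero.

The field $b_{n+1}-b_n$ vanishes at all times outside $U_n\setminus U_{n+1}$. These sets are disjoint and
$\alpha_n\to0$. Therefore $b_n$ converges in $C([0,1];L^d)$ to a field $b$ with
$\sup_t\|b(t)\|_d\le C\alpha_0$, and each $b(t,\cdot)$ is zero or a single pulse. We choose $\alpha_0$ so that
$C\alpha_0\le\eps$.

Put $\beta^n_t:=b_n(t,X^n_t)$. Then $\beta^{n+1}-\beta^n=\1_{U_n}\beta^{n+1}$, and the norms of these
differences in $L^1(\dif t\times\bP)$ are summable by Lemma \ref{Lstep}. Let $\beta$ be the limit of
$\beta^n$, and let $X_t:=W_t+\int_{1/2}^t\beta_s\dif s$. This process is continuous and adapted, and
$\E\sup_t|X^n_t-X_t|\to0$. At times outside $U_n$, neither $b_m$ nor $X^m$ changes for $m\ge n$.
As $|U_n|\to0$, we conclude that $\beta_t=b(t,X_t)$ for almost all $t$. Also $X_1=X^0_1=W_1+\zeta$.

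Write $X=\Phi(\zeta,W|_{[1/2,1]})$ with $\Phi$ nonanticipative. For every $x$, the laws of
$(x+W)|_{[1/2,1]}$ and $W|_{[1/2,1]}$ are equivalent. The equation contains no stochastic integral, and
$b=0$ on $[0,\frac12]$. So the process that equals $x+W$ on $[0,\frac12]$ and
$\Phi(v,(x+W)|_{[1/2,1]})$ on $[\frac12,1]$ is the required strong solution.
\end{proof}

\section{Outside the range: Proof of Theorem \ref{T3}}

(i) If $p\le d$, use the drift of Theorem \ref{T2}. If $p>d$ and $\frac dp+\frac2q>1$, we recall an
example of the type given in \cite{GG}. Let
$$b(t,x)=\alpha t^{\alpha-1}\operatorname{sgn}(x_1)\1_{\{|x|\le2t^\alpha\}}e_1.$$
It belongs to $\mL^p_q$ if $\alpha<\frac12$ is close to $\frac12$. Both processes $W_t\pm t^\alpha e_1$ solve
\eqref{SDE} up to the positive time $\inf\{t>0:|W_t|\ge t^\alpha\}$, and they can be continued by \cite{Ve}.
Their first coordinates have opposite signs for small $t$, so their laws differ.

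\smallskip
(ii) We use alternating shears, which were used for drifts in \cite{HR}. Put
$$\Xi(t,x):=\begin{cases}e_2\otimes(e_1\cos x_1+e_2\sin x_1),&1<t\le2,\\
e_1\otimes(e_1\cos x_2+e_2\sin x_2),&2<t\le4.\end{cases}$$
Let $N,K\ge1$ be chosen below. Set $\sigma(0,\cdot)=I$, and for $k\ge1$ and $4^{-k}<t\le4^{1-k}$ set
$$\sigma(t,x):=I+2^{-k}\chi_K(2^kx)\,\Xi(4^kt,4^kNx).$$
Then {\bf (H$^\sigma$)} holds, $|\sigma-I|\le C\sqrt t$, and
$|\nabla\sigma|\le Ct^{-1/2}\1_{\{|x|\le C\sqrt t\}}$. So $\sigma$ is uniformly $\frac12$-H\"older in $x$, and
$\nabla\sigma\in\mL^p_q$ for every $(p,q)\notin\sI$. Uniqueness in law holds by \cite[Theorem 7.2.1]{SV}.

Let $X,X'$ be the solutions that start at time $4^{-n}$ from $0$ and from $4^{-n}e_1$. Their difference lies
in the span of $e_1,e_2$. For $k\le n$ put
$$\xi_k:=2^k(|X|+|X'|)_{4^{-k}},\qquad z_k:=4^k(X'-X)_{4^{-k}},\qquad
\mathcal V_k:=(1+|z_k|^{-1/8})e^{\xi_k}.$$
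Fix $1\le k\le n$, condition on $\sF_{4^{-k}}$, and write $\xi=\xi_k$, $z=z_k$. For $t\in[1,4]$ let
$Z_t:=4^k(X'-X)_{4^{-k}t}$ and $M:=\sup_{t}2^k(|X|+|X'|)_{4^{-k}t}$. Then $Z_1=z$ and $Z_4=4z_{k-1}$.
In these variables the diffusion matrix is bounded by $\frac32$ and has Lipschitz constant at most
$CN$. It\^o's formula therefore gives
\begin{equation}\label{crude}
\E e^{2M}\le Ce^{2\xi},\qquad\E e^{2\xi_{k-1}}\le Ce^\xi,\qquad\E|Z_4|^{-1/2}\le C_N|z|^{-1/2}.
\end{equation}
Here and below, $C$ is independent of $k,N,K$, and $C_N$ is independent of $k,K$.

Suppose for a moment that $\chi_K$ is replaced by $1$. On $[1,2]$, the component $Z^1$ is constant, and $Z^2$ is a
martingale whose quadratic variation has the constant rate $|e^{iNz^1}-1|^2$. On $[2,4]$ the roles are
exchanged. So, with independent standard normal variables $\mathcal N,\mathcal N'$,
$$Z^2_4=Z^2_2=z^2+|e^{iNz^1}-1|\,\mathcal N,\qquad Z^1_4=z^1+\sqrt2\,|e^{iNZ^2_2}-1|\,\mathcal N'.$$
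Recall that $\E|u+v\mathcal N|^{-1/4}\le C(|u|\vee|v|)^{-1/4}$. If $|z^1|>1/N$, this gives
$\E|Z_4|^{-1/4}\le CN^{1/4}$. If $|z^1|\le1/N$, it gives $\E|Z^2_2|^{-1/4}\le C|z|^{-1/4}$. Distinguishing the cases
$|Z^2_2|\le1/N$ and $|Z^2_2|>1/N$, we also have
$$\E\big(|Z_4|^{-1/4}\,\big|\,Z_2\big)\le C(N|Z^2_2|)^{-1/4}+N^{1/4}.$$

The systems with and without the cutoff agree on $\{M<K\}$. On the complement we use
\eqref{crude} and the Cauchy--Schwarz inequality. For the true system this yields
$$\E|Z_4|^{-1/4}\le CN^{1/4}+\big(CN^{-1/4}+C_Ne^{\xi-K}\big)|z|^{-1/4}.$$
By the Cauchy--Schwarz inequality and \eqref{crude} again,
$$\E(\mathcal V_{k-1}\,|\,\sF_{4^{-k}})\le CN^{1/8}e^{\xi/2}+\big(CN^{-1/8}+C_Ne^{-K/2}\big)|z|^{-1/8}e^\xi.$$
If we choose first $N$ and then $K$ large, the right side is at most $\frac12\mathcal V_k+C'_N$. Since
$\mathcal V_n\le2e$, we conclude that $\E|X'_1-X_1|^{-1/8}$ is bounded uniformly in $n$.

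Extend $X,X'$ as constants to $[0,4^{-n}]$. The laws of $(X,X',W)$ are tight. Since $\sigma$ is
bounded and continuous in $x$, every limit consists of two solutions that start from $0$ and are driven by the same
$W$. By Fatou's lemma, $X_1\ne X'_1$ a.s. \qed

\section{Planar endpoint case: Proof of Theorem \ref{T4}}

Write $s(x):=\log(1/|x|)$, $\gamma(s):=s^{-2/3}$ and $\hat x:=x/|x|$. We use two equations. Their
coefficients are smooth off the origin, satisfy {\bf (H$^\sigma$)}, and equal $(I,0)$ outside a
compact set. Near the origin they have the form
$$b(x)=\kappa(s(x))/\bar x,\qquad\sigma(x)\hat x=\hat x,\qquad\sigma(x)(i\hat x)=\nu(s(x))\,i\hat x,$$
with
\begin{align*}
\text{(a)}\quad&\kappa=-\tfrac2s+i\gamma,&&\nu=1;\\
\text{(b)}\quad&\kappa=\tfrac12\gamma^2+i\gamma\big(1-\tfrac5{3s}\big),&&\nu^2=1-\tfrac4s-\gamma^2.
\end{align*}
In both cases $\kappa=i\gamma+O(1/s)$, $\kappa',\kappa''=O(\gamma/s)$, and near the origin
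\begin{equation}\label{rad}
\dif|X|=\hat X\cdot\dif W+\Big(\frac12-\frac2{s(X)}\Big)\frac{\dif t}{|X|}.
\end{equation}
Case (a) is the equation in (i). Its radial part keeps the process near the origin, and its
rotational part separates nearby solutions.

\subsection{Weak well-posedness}
In case (a), $b\in L^2$ because $\int^\infty s^{-4/3}\dif s<\infty$. By \cite[Theorem 1.4]{XXZZ}, there is
a solution that satisfies \eqref{Kry} uniformly in $x$. Let $X$ be any solution, and let
$\mathscr L=\frac12\Delta+b\cdot\nabla$. For $0<r\le1$ we have $\mathscr L|x|^2\le C$ and
$$\mathscr L(|x|^2+r^2)^{1/4}\ge\tfrac1{16}(|x|^2+r^2)^{-3/4}-C.$$
Hence It\^o's formula gives
\begin{equation}\label{small}
\E\int_0^\infty e^{-t}\1_{\{|X_t|\le2r\}}\dif t\le Cr^{3/2}.
\end{equation}
(A solution on $[0,T]$ can be continued to $[0,\infty)$.) Split $b$ into a bounded part and a part that is
small in $L^2$. Since $W^{1,3/2}\subset L^6$, a Neumann series shows that for all large $\lambda$ and all
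$f\in C_c^\infty$, the equation $\lambda u-\mathscr Lu=f$ has a solution $u\in W^{2,3/2}\subset C_b^{2/3}$. It is
smooth off the origin, and $|\nabla u|\le C|x|^{-1/3}$ near the origin by interior estimates. The
smooth function $u_r:=u-\chi_r(u-u(0))$ therefore satisfies
$$|\lambda u_r-\mathscr Lu_r-f|\le Cr^{-4/3}\1_{\{|x|\le2r\}}.$$
Apply It\^o's formula to $u_r$, use \eqref{small}, and let $r\to0$. We get
$u(x)=\E\int_0^\infty e^{-\lambda t}f(X_t)\dif t$. This determines the marginals of $X$, and uniqueness in law
follows as in Section 4.

For (ii), let $\sigma$ be as in (b). Let $H(x):=xe^{i\phi(|x|)}$, where $\phi$ is smooth on $(0,\infty)$, vanishes
for large $|x|$, and equals $3s^{1/3}$ near the origin. This map is bi-Lipschitz. In the coordinates
$x=e^{y+i\theta}$, the generator of (b) near the origin is
$$|x|^{-2}\Big(\tfrac12\p_y^2-\tfrac2s\p_y+\tfrac12\nu^2\p_\theta^2+\Im\kappa\,\p_\theta\Big).$$
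Since $\p_y\phi=-\gamma$ and $\p_y^2\phi=-\frac{2\gamma}{3s}$, this operator annihilates $H$. The coefficient in
(ii) is $\tilde\sigma:=(\nabla H\,\sigma)\circ H^{-1}$, with $\tilde\sigma(0):=I$. Near the origin,
$\tilde\sigma=e^{i\phi}(I+O(\gamma))$ and $|\nabla\tilde\sigma|\le C\gamma/|x|$. So $\tilde\sigma$ has the stated
properties. By \cite[Theorem 7.2.1]{SV} and \cite[Theorem 1.4]{XXZZ}, the equation
$\dif Y=\tilde\sigma(Y)\dif W$ has a solution that is unique in law and satisfies \eqref{Kry}. The process
$X=H^{-1}(Y)$ then solves an equation of type (b).

In both cases, \eqref{Kry} justifies It\^o's formula for Lipschitz functions whose second derivatives
lie in $L^{3/2}_{\rm loc}$. This covers the use of $H^{-1}$ above and formula \eqref{rad}.

\subsection{A Lyapunov function for two solutions}
Let $X,X'$ be solutions of (a) or (b) driven by the same $W$. Put
\begin{gather*}
Z=X'-X,\qquad M=\tfrac12(X+X'),\qquad R=|X|+|X'|,\\
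s=\log\frac1R,\qquad S=\log\frac1{|Z|}\ge s,\qquad D=\frac{|Z|^2}{|X||X'|R^2},\qquad\gamma=\gamma(s).
\end{gather*}
For an It\^o process $U$ we write $\dif U=\cA U\dif t+\cB U\cdot\dif W$.

\begin{lemma}\label{Llyap}
There are $s_0$, $C_2$ and a function $\ell$ of $(X,X')$ such that, on $\{s\ge s_0,\ Z\ne0\}$,
\begin{equation}\label{ell}
S\le-\ell\le2S,\qquad\cA\ell\ge\tfrac12\gamma^2R^{-2}+\gamma D,\qquad|\cB\ell|^2\le C_2\gamma^2R^{-2},
\end{equation}
and $\Psi:=(-\ell)^{-1/4}-1/s$ satisfies $\cA\Psi\ge0$.
\end{lemma}
\begin{proof}
Throughout, $s$ is large.

\emph{Step 1.} We have $(|X||X'|)^{-1}=D+|\hat X+\hat X'|^2R^{-2}$. So \eqref{rad} gives
$|\cB\log R|\le2/R$ and
\begin{equation}\label{logR}
\cA\log R=\tfrac12D-Q,\qquad Q:=\frac2R\Big(\frac1{s(X)|X|}+\frac1{s(X')|X'|}\Big).
\end{equation}
Since $s(X),s(X')\ge s$, and since $r\log(1/r)$ is increasing for small $r$,
\begin{equation}\label{Q}
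\frac4{sR^2}\le Q\le\frac2s\big(D+4R^{-2}\big).
\end{equation}

\emph{Step 2.} Consider first case (a) on $\{|Z|\le|M|/2\}$. There $2|M|\le R\le\frac52|M|$, and $D$ is
comparable to $|Z|^2R^{-4}$. Evaluate $\kappa$ at $s(M)$, and put
$$\psi:=\arg(Z/M),\qquad w:=\kappa e^{-2i\psi},\qquad\mathcal E:=\gamma D+\gamma s^{-1}R^{-2}.$$
We have $\nabla b(M)Z=-\kappa\bar Z/\bar M^2+O(\gamma s^{-1}|Z|R^{-2})$ and
$|\nabla^jb(M)|\le C\gamma R^{-1-j}$. Taylor expansion at the midpoint $M$ gives
$$\dif\log M=\frac{\dif W}M+\Big(\frac\kappa{|M|^2}+O(\mathcal E)\Big)\dif t,\qquad
\dif\log Z=\Big(-\frac w{|M|^2}+O(\mathcal E)\Big)\dif t.$$
Hence $\dif\langle\psi\rangle=|M|^{-2}\dif t$ and $\cA\psi=-(\Im w+\Im\kappa)|M|^{-2}+O(\mathcal E)$. Note that
$\gamma^3\le\gamma/s$. Up to errors $O(|M|^2\mathcal E)$, we therefore have
\begin{gather*}
|M|^2\cA w=-2w+2iw(\Im w+\Im\kappa),\\
|M|^2\cA(w^2)=-8w^2,\qquad|M|^2\cA(w\Im\kappa)=-2w\Im\kappa.
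\end{gather*}
Define the corrector $g:=-\frac12\Re w-\frac1{16}\Re(w^2)+\frac12\Im\kappa\,\Im w$. The terms of first order cancel,
and we are left with
$$\cA(\log|Z|+g)=\frac{(\Im w)^2+\frac12\Re(w^2)}{|M|^2}+O(\mathcal E)=\frac{|\kappa|^2}{2|M|^2}+O(\mathcal E).$$

Put $\ell_0:=\log|Z|+\chi(4Z/M)\,g$. On $\{|Z|\le|M|/4\}$ the last formula applies to $\ell_0$. On
$\{|Z|\ge|M|/4\}$ we have $R\le9|Z|$, so $D\ge(81|X||X'|)^{-1}\ge cR^{-2}$. There
$$|\cA\ell_0|\le\frac{|b(X)|+|b(X')|}{|Z|}+\frac{C\gamma}{R^2}\le C\gamma D.$$
Since $\gamma/s=o(\gamma^2)$, in both regions
\begin{equation}\label{ell0}
\cA\ell_0\ge\gamma^2R^{-2}-C_1\gamma D,\qquad|\cB\ell_0|\le C\gamma/R.
\end{equation}
In case (b) we have in addition $\cB M=I+O(1/s)$ and $|\cB Z|\le C|Z|/(sR)$. This changes $\cA\ell_0$ by
$O(\gamma s^{-1}R^{-2})$ and $\cB\ell_0$ by $O(1/(sR))$. So \eqref{ell0} remains true.

\emph{Step 3.} The function $-3s^{1/3}$ is convex in $\log R$, with derivative $\gamma$. By \eqref{logR} and
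\eqref{Q}, $\cA(-3s^{1/3})\ge\frac14\gamma D-8\gamma s^{-1}R^{-2}$. Hence
$\ell:=\ell_0-12(C_1+1)s^{1/3}$ satisfies \eqref{ell}.

Next, \eqref{logR} and the lower bound in \eqref{Q} give
$$\cA(-1/s)=-s^{-2}(\tfrac12D-Q)-s^{-3}|\cB\log R|^2\ge-\tfrac12s^{-2}D.$$
Since $(-\ell)^{-1/4}$ is convex and increasing in $\ell$, we obtain
$$\cA\Psi\ge cS^{-5/4}\big(\gamma^2R^{-2}+\gamma D\big)-\tfrac12s^{-2}D.$$
If $S\le2s$, the right side is nonnegative because $\frac54+\frac23<2$. If $S>2s$, then $|Z|/R\le e^{-S/2}$,
and so $D\le16e^{-S}R^{-2}$. The right side is again nonnegative, because $\gamma^2\ge S^{-4/3}$.
\end{proof}

\subsection{Conclusion}
Enlarge $s_0$ so that $s_0\ge4$ and $r_0:=e^{-s_0}$ satisfies $r_0^2\le T/4$. Put $r_1:=e^{-4s_0}$.
Fix $x$. For $x'\ne x$, the Yamada--Watanabe coupling gives solutions $X,X'$ from $x,x'$ that are driven by the
same $W$. Let $\tau_0:=\inf\{t:R_t\le r_1\}$ and $\tau_1:=\inf\{t\ge\tau_0:R_t\ge r_0\}$.

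There is $p_0>0$ such that $\bP(\tau_0\le T/2)\ge p_0$ for all $x'$ near $x$. This is clear if
$|x|<r_1/2$. Otherwise, $X$ reaches $B_{r_1/4}$ before time $T/2$ with positive probability, by the support
theorem. Up to that time the solution depends continuously on its starting point, because the coefficients
are Lipschitz away from the origin. For the same reason, $Z\ne0$ on $[0,\tau_0]$.

We now work on $\{\tau_0\le T/2\}$, conditionally on $\sF_{\tau_0}$. By \eqref{ell}, $e^{-\ell/C_2}$ is a
nonnegative local supermartingale until $\tau_1$ or the first zero of $Z$. It cannot explode, so $Z\ne0$
up to $\tau_1$. Since $\cA|X|^2\ge1$, we have $\E(\tau_1-\tau_0)\le r_0^2\le T/4$. Thus
$\tau:=\tau_1\wedge(\tau_0+T/2)$ equals $\tau_1$ with probability at least $\frac12$. By Lemma \ref{Llyap},
$\Psi$ is a bounded submartingale on $[\tau_0,\tau]$, and $\Psi_{\tau_0}\ge-1/(4s_0)$. Therefore
$$\E S_\tau^{-1/4}\ge\E\Psi_\tau+\E\frac1{s_\tau}\ge-\frac1{4s_0}+\frac1{2s_0}=\frac1{4s_0}.$$
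The function $\varphi(r):=|\log(r\wedge r_0)|^{-1/4}$ is bounded and continuous, with $\varphi(0)=0$. Removing the
conditioning, we have shown that
$$\E\sup_{t\le T}\varphi(|X'_t-X_t|)\ge\frac{p_0}{4s_0}\qquad\text{for all $x'\ne x$ near $x$}.$$

Let $x'\to x$. The uniform estimate \eqref{Kry} gives tightness of $(X,X',W)$. It also allows us to pass to the
limit in the equation, as in \eqref{conv}. In case (b) we do this for $Y=H(X)$ and $Y'=H(X')$. The
limit consists of two solutions from the same point, driven by the same $W$, which differ on $[0,T]$ with
positive probability. As uniqueness in law holds, there is no strong solution. \qed

\end{document}
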